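\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\hcap}{\mathrm{hcap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{The topology of the planar Brownian trace is random and rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

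\begin{abstract}
Let $B$ be a planar Brownian motion. We show that the trace $B[0,1]$ is a.s.\ not homeomorphic to the trace of an independent Brownian motion. In fact, no non-empty open subset of one trace is homeomorphic to an open subset of the other. We also show that the trace is a.s.\ rigid, meaning that the identity is the only homeomorphism between open subsets of it. Thus the topology of an arbitrarily small neighborhood of a point distinguishes that point from every other point of the trace. Our homeomorphisms are not assumed to extend to the plane or to respect the order in which points are visited.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\parindent 0pt
\setlength{\parskip}{0.2cm plus1mm minus1mm}

\section{Introduction}
\label{sec:intro}

The trace of planar Brownian motion is the basic example of a conformally invariant random fractal. It is a locally connected continuum with zero area and Hausdorff dimension $2$ (see \cite{mp}). It has cut points \cite{burdzy}, and these form a set of dimension $3/4$ \cite{lawler-cut,lsw2}. Like most known features of the trace, these are the same for almost every sample.

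For many random fractals, the whole topological type is the same for almost every sample. The Brownian map is a sphere \cite{lgp}, the continuum random tree is homeomorphic to a fixed self-similar dendrite \cite{ch}, and the carpet of a simple conformal loop ensemble is a Sierpi\'nski carpet by Whyburn's criterion \cite{whyburn58}. It is natural to ask whether there is a deterministic space which plays this role for the Brownian trace. Our first result says that there is none, even locally.

Throughout, $B$ is a standard Brownian motion in $\C$, an \emph{interval} is a compact subinterval of $[0,\infty)$ of positive length, and $B(I)$ carries the subspace topology.

\begin{theorem}
\label{thm:random}
Fix a compact, locally connected metric space $X$. It a.s.\ holds for every interval $I$ that no non-empty open subset of $B(I)$ is homeomorphic to an open subset of $X$.

Moreover, if $B'$ is an independent Brownian motion, then it a.s.\ holds for all intervals $I,J$ that no non-empty open subset of $B(I)$ is homeomorphic to an open subset of $B'(J)$.
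\end{theorem}

We now place Theorem~\ref{thm:random} in context. The topology of conformally invariant fractals has mostly been studied through the way in which their complementary components touch. The question of whether these components form a connected graph was posed for Brownian motion in \cite[Open Problem~4]{mp}. It was studied for $\SLE_\kappa$ with $\kappa\in(4,8)$ in \cite{gp,lz}, and answered for the $\SLE$ fan by Doherty, Kavvadias, and Miller \cite{dkm}. That question asks for a property which almost every sample has. Theorem~\ref{thm:random} shows that no list of such properties can characterize the Brownian trace up to homeomorphism.

The closest earlier result that we know of is due to Yearwood \cite{yearwood}. He showed for $\kappa\in(4,8)$ that there is a.s.\ no homeomorphism \emph{of the closed half-plane} which takes the range of one $\SLE_\kappa$ to that of an independent one. Curien, Miermont, and Riera \cite{cmr} conjectured that independent stable gaskets are not homeomorphic. Both of these objects can be encoded by stable processes in a way which displays their complementary components. We do not have such an encoding of the Brownian trace. Also, in Theorem~\ref{thm:random} there is no boundary or marked point which a homeomorphism has to preserve.

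A second theme of \cite{dkm} is how much one can read off from a random fractal after forgetting how it was built. It is shown there that the fan, as a closed subset of the plane, determines its flow lines. A non-simple $\SLE$, on the other hand, is not determined by its range \cite{msw}. Our second result concerns what is left of the Brownian trace when its embedding in the plane is forgotten as well. Enough is left to tell any two points apart.

\begin{theorem}
\label{thm:rigid}
The following holds a.s. For all intervals $I,J$ and all open sets $U\subseteq B(I)$ and $V\subseteq B(J)$, every homeomorphism $\varphi\colon U\to V$ satisfies $\varphi(z)=z$ for all $z\in U$.
\end{theorem}

In particular, the homeomorphism group of $B[0,1]$ is trivial, and no homeomorphism between neighborhoods of two distinct points takes one point to the other. Since $B(I)=B(J)$ only when $I=J$, the continua $B(I)$ are pairwise non-homeomorphic as $I$ ranges over all intervals. Miller and Tian \cite{mt} recently proved a rigidity theorem for quasisymmetric maps of the Brownian sphere. Theorem~\ref{thm:rigid} requires no regularity beyond continuity.

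The difficulty in both theorems is that a local pattern which can occur at all will typically occur densely in every sample. One therefore needs infinitely many random features whose locations are singled out by the topology. We find them in the \emph{beads} of the path, which are its pieces between consecutive cut times. The two ends of a bead cannot be separated by removing two points, but it turns out that they can be separated by removing three. We record the way in which the separating triples overlap as a monotone subset of $\Z^2$, which we call the \emph{staircase} of the bead. We then show that any pattern which occurs in a staircase must recur arbitrarily close to the start of the bead. A staircase which has positive probability would thus have to be periodic, and we rule this out. The idea of distinguishing samples by an infinite sequence of combinatorial data appears in \cite{yearwood}. Our main probabilistic input is Vir\'ag's Poissonian description of the beads \cite{virag}.

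Our arguments use planarity and conformal invariance. They do not treat three-dimensional Brownian motion, and they do not decide whether the adjacency graphs of two independent traces can be isomorphic as abstract graphs.

\subsection*{Outline.} Section~\ref{sec:prelim} collects background on Brownian motion and on continua. In Section~\ref{sec:staircase} we construct the staircase, and in Section~\ref{sec:nonatomic} we use it to show that the topological type of a bead has no atoms. We deduce Theorems~\ref{thm:random} and~\ref{thm:rigid} in Section~\ref{sec:proofs}. Appendix~\ref{app} contains a support lemma and a discussion of measurability.

\section{Preliminaries}
\label{sec:prelim}

We treat cut times and multiple points in Section~\ref{subsec:cut}, Brownian excursions in Section~\ref{subsec:excursion}, and the topological tools in Section~\ref{subsec:continua}.

\subsection{Cut times and multiple points}
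\label{subsec:cut}

A time $r\in(q,q')$ is a \emph{cut time of a path $W$ on $[q,q']$} if $W[q,r)\cap W(r,q']=\emptyset$. Let $W$ be a planar Brownian motion. We will use the following two results.
\begin{enumerate}[(B1)]
\item (\cite{lawler-cut,lsw2}) Uniformly for $r$ in compact subsets of $(0,1)$, we have as $\eps\to0$ that
\[ \p\big[W[0,r-\eps]\cap W[r+\eps,1]=\emptyset\big]\leq\eps^{5/8+o(1)}.\]
\item (\cite{bw}) Almost surely, no point on the boundary of a component of $\C\setminus W[0,1]$ is visited three times during $[0,1]$.
\end{enumerate}
The next two lemmas are variants of the absence of double cut points, which goes back to \cite{bl}. We prove them in the form that we need.

\begin{lemma}
\label{lem:two_cuts}
Fix disjoint intervals $I,J$. Almost surely, there are no cut times $r$ on $I$ and $r'$ on $J$ with $W(r)=W(r')$.
\end{lemma}
\begin{proof}
It suffices to consider cut times in fixed intervals $I_0,J_0$ contained in the interiors of $I,J$. Cover $I_0$ and $J_0$ by consecutive intervals of length $\eps$. Call one of these \emph{possible} if deleting it and its two neighbors from $I$ (or from $J$) leaves two time intervals with disjoint images. An interval which contains a cut time is possible. By (B1) and independence, the expected number of pairs of possible intervals, one from each cover, is at most $\eps^{-3/4+o(1)}$.

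Condition on the increments of $W$ within $I$ and within $J$. The displacement of $W$ between the left endpoints of a pair has a bounded conditional density, since it includes the increment across the gap between $I$ and $J$. Hence the probability that some possible pair has displacement at most $2\eps^{0.45}$ is at most $\eps^{0.9-0.75+o(1)}$. This tends to $0$, so the result follows from the H\"older continuity of $W$.
\end{proof}

We say that $W$ \emph{winds just after $\sigma$} if for every $\delta>0$ the set $W(\sigma,\sigma+\delta)$ contains a closed curve which separates $W(\sigma)$ from $\infty$. This a.s.\ holds at any finite stopping time.

\begin{lemma}
\label{lem:arms}
The following holds a.s. Suppose that $W(r)=W(r')=z$ and $0<\delta<\min(r,r',|r-r'|/2)$. Then either $W[r-\delta,r)$ meets $W[r'-\delta,r'+\delta]\setminus\{z\}$, or there is $\sigma\in[r-\delta,r]$ such that $W(\sigma)=z$ and $W$ winds just after $\sigma$. The same holds with time reversed.
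\end{lemma}
\begin{proof}
Fix disjoint intervals $[q,q']$ and $J$ with positive rational endpoints, and let $\sigma$ be the first time after $q$ at which $W$ is in $W(J)$. Given $W|_J$, the law of $W|_{[q,q']}$ is absolutely continuous with respect to that of a Brownian motion with some initial distribution. Therefore $W$ a.s.\ winds just after $\sigma$ if $\sigma<q'$.

Now choose these intervals so that $r-\delta<q<r<q'$ and $r'\in J\subseteq[r'-\delta,r'+\delta]$. Then $\sigma\leq r$. If the first alternative fails, then $W(\sigma)=z$. The last assertion follows from time-reversal symmetry.
\end{proof}

\subsection{Brownian excursions and their beads}
\label{subsec:excursion}

A \emph{Brownian excursion} in the upper half-plane $\h$ is a process $Y$ whose real and imaginary parts are an independent Brownian motion and three-dimensional Bessel process. It starts from $0$ unless we say otherwise. It is transient and scale invariant. Started from $w\in\h$, its law up to a fixed time is equivalent to that of Brownian motion restricted to paths which stay in $\h$. Thus (B2) and Lemmas~\ref{lem:two_cuts} and~\ref{lem:arms} apply to $Y$ at positive times.

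Suppose that $F\subseteq\h\cup\{0\}$ is compact and connected and contains $0$. Let $U$ be the unbounded component of $\h\setminus F$ and let $g_F\colon U\to\h$ be the conformal map with $g_F(z)-z\to0$ as $z \to \infty$. An excursion from $w\in U$ avoids $F$ with positive probability. Conditionally on this, its image under $g_F$ is a time-changed excursion from $g_F(w)$ (see \cite{lawler-book,virag}).

For compact $E\subseteq\overline\h$, the half-plane capacity is $\hcap(E)=\lim_{y\to\infty}y\,\E_{iy}[\im\, W(\tau)]$, where $\tau$ is the hitting time of $E\cup\R$. It is monotone and subadditive, and $\hcap(rE)=r^2\hcap(E)$. For compact $E\subseteq U$ we have $\hcap(F\cup E)=\hcap(F)+\hcap(g_F(E))$.

The cut times of $Y$ on $[0,\infty)$ form a closed subset of $(0,\infty)$ which accumulates at $0$ and $\infty$. If $s<t$ are consecutive cut times, we call $Y[s,t]$ a \emph{bead} and mark the points $Y(s)$ and $Y(t)$. We let $\xi$ be the image of the curve $Y|_{[s,t]}$ under $g_{Y[0,s]}$, translated to start from $0$ and viewed modulo time change. Its \emph{size} is $|\xi|=\hcap(Y[0,t])-\hcap(Y[0,s])$.

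Vir\'ag \cite{virag} proved that the curves $\xi$, indexed by a local time on the set of cut times, form a Poisson point process. He also proved that the half-plane capacity, as a function of this local time, is a stable subordinator of index $1/2$. By the compensation formula and scale invariance, this takes the following form.

\begin{theorem}[Vir\'ag]
\label{thm:virag}
There are $\sigma$-finite measures $\Lambda$ and $\bn$ such that for all non-negative measurable $\Phi,\Psi$,
\begin{equation}
\label{eqn:virag}
\E\Big[\sum_{\text{beads }Y[s,t]}\Phi(Y|_{[0,s]})\,\Psi(\xi)\Big]=\Lambda(\Phi)\,\bn(\Psi).
\end{equation}
We have $\Lambda(\hcap\leq C)<\infty$ for each $C<\infty$, and $\bn(|\xi|>x)=c_0x^{-1/2}$ for a constant $c_0 \in (0,\infty)$. The law of $x^{-1/2}\xi$ under $\bn(\,\cdot\mid|\xi|>x)$ does not depend on $x$.
\end{theorem}

\subsection{Locally connected continua}
\label{subsec:continua}

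Let $A$ be a locally connected metric continuum and let $a,b\in A$ be distinct. Recall that connected open subsets of $A$ are path connected. A \emph{separator} is a finite set $S\subseteq A\setminus\{a,b\}$ such that $a$ and $b$ lie in different components of $A\setminus S$. A \emph{frame} is a triple of arcs in $A$ from $a$ to $b$, any two of which meet only at $a$ and $b$. We will use three classical results.
\begin{enumerate}[(T1)]
\item (The $n$-arc theorem; see \cite{whyburn48}.) If there is no separator with at most two points, then there is a frame.
\item (\cite[Chapter~VI, \S3]{whyburn42}) If $A\subseteq\C$ and $S$ is a separator, then there is a Jordan curve which separates $a$ from $b$ in $\C$ and meets $A$ only in points of $S$.
\item (\cite[Chapter~III, \S9]{whyburn42}) All but countably many of the local separating points of $A$ have order two.
\end{enumerate}
Here a point is \emph{local separating} if its removal disconnects one of its connected open neighborhoods. A point of order two has arbitrarily small neighborhoods whose boundaries have two points.

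\begin{definition}
\label{def:block}
Let $X$ be a compact, locally connected metric space. A \emph{block} of $X$ is a compact set $A\subseteq X$ with marked points $a\neq b$ such that the boundary of $A$ in $X$ is $\{a,b\}$, the set $A\setminus\{a,b\}$ is connected, and $A$ contains a frame from $a$ to $b$.
\end{definition}

Homeomorphisms between blocks or beads are always required to preserve the ordered pair of marked points.

\begin{lemma}
\label{lem:countable}
A compact, locally connected metric space has only countably many blocks.
\end{lemma}
\begin{proof}
The space $X$ has finitely many components. The marked points of a block are local separating points. They do not have order two, because three arcs of the frame leave each of them. By (T3), there are only countably many choices for $a$ and $b$. Given these, $A\setminus\{a,b\}$ is one of the countably many components of $X\setminus\{a,b\}$.
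\end{proof}

\section{The staircase of a bead}
\label{sec:staircase}

In this section we attach a subset of $\Z^2$ to each bead of the excursion $Y$. Probability is used only in Section~\ref{subsec:separators}. We write $A=Y[s,t]$ for a bead, with marked points $a=Y(s)$ and $b=Y(t)$.

\subsection{Separators}
\label{subsec:separators}

\begin{proposition}
\label{prop:regular}
The following hold a.s.
\begin{enumerate}[(i)]
\item If $r$ is a cut time of $Y$, then $Y(r)$ is visited only once.
\item Let $S$ be a minimal separator of a bead $A$ and let $V$ be the component of $A\setminus S$ containing $a$. Then each point of $S$ is visited only once, and at that time $Y$ passes from $V$ to $A\setminus(V\cup S)$ or vice versa.
\item No bead has a separator with at most two points.
\end{enumerate}
\end{proposition}
\begin{proof}
\noindent{\it Step 1. Proof of (i).} Suppose that $r$ is a cut time and that $Y(r')=Y(r)=z$ for some $r'>r$. The set $Y[0,r)$ does not contain $z$ and does not meet the image of a small interval around $r'$. By Lemma~\ref{lem:arms}, $Y$ winds just after $r$. But $Y[0,r)$ has to meet every sufficiently small closed curve around $z$, which is a contradiction. The case $r'<r$ follows in the same way from the time-reversed statement.

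By (i), we have $Y[0,s]\cap A=\{a\}$ and $Y[t,\infty)\cap A=\{b\}$ for every bead.

\noindent{\it Step 2. Proof of (ii).} Let $z\in S$. By minimality, the Jordan curve from (T2) passes through $z$. Hence $z$ is an endpoint of an arc which otherwise lies in $\C\setminus A$. In particular, $A$ does not contain arbitrarily small closed curves around $z$. By (B2), applied to rational subintervals of $(s,t)$, the point $z$ is visited at most twice. Minimality also implies that both $V$ and $V'=A\setminus(V\cup S)$ accumulate at $z$.

Suppose that $z$ is visited at two times $r\neq r'$. For small $\delta$, the four \emph{arms}
\[ Y[r-\delta,r),\quad Y(r,r+\delta],\quad Y[r'-\delta,r'),\quad Y(r',r'+\delta]\]
avoid $S$ and cover a punctured neighborhood of $z$ in $A$. Each lies in $V$ or in $V'$, and both possibilities occur. By Lemma~\ref{lem:arms}, each arm at $r$ meets an arm at $r'$ and vice versa. If the two arms at one of these times were in the same set, then all four would be. So at each of $r,r'$ one arm lies in $V$ and the other in $V'$. Then $r$ and $r'$ are cut times on disjoint rational intervals, contradicting Lemma~\ref{lem:two_cuts}.

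Thus $z$ is visited once. One of its two arms lies in $V$ and the other in $V'$.

\noindent{\it Step 3. Proof of (iii).} The path $Y|_{[s,t]}$ starts in $V$ and ends in $V'$, so by (ii) a minimal separator has an odd number of points. If it had one point, the time of the visit to this point would be a cut time of $Y$ in $(s,t)$. There is no such time.
\end{proof}

We call a path \emph{regular} if it satisfies the conclusions of Proposition~\ref{prop:regular}, and we assume for the rest of this section that $Y$ is regular.

\subsection{Necks}
\label{subsec:necks}

A \emph{neck} of $A$ is a separator with three points. By Proposition~\ref{prop:regular}, the necks are exactly the sets $S=\{Y(t_1),Y(t_2),Y(t_3)\}$ with $s<t_1<t_2<t_3<t$ for which
\begin{equation}
\label{eqn:sides}
A^-(S):=Y[s,t_1)\cup Y(t_2,t_3)\quad\text{and}\quad A^+(S):=Y(t_1,t_2)\cup Y(t_3,t]
\end{equation}
are disjoint. These two sets are open in $A$ and partition $A\setminus S$. We put
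\[ \tau(S)=t_3\quad\text{and}\quad L(S)=A^-(S)\cup S\subseteq Y[s,\tau(S)].\]

By (T1), $A$ has a frame. Choose an arc in $Y[0,s]$ from $0$ to $a$ and an arc in $Y[t,\infty)$ from $b$ to $\infty$. These extend each arc of the frame to a crosscut of $\h$ from $0$ to $\infty$. We name the arcs of the frame $\alpha,\beta,\gamma$ so that the crosscuts are ordered from left to right. This order can be read off from the cyclic order of the four arcs at $a$, and equally from that of the four arcs at $b$. In particular, it does not depend on the two auxiliary arcs. The middle crosscut meets $A$ only in $\beta$, so
\begin{equation}
\label{eqn:planar}
\text{every path in $A$ from $\alpha\setminus\{a,b\}$ to $\gamma\setminus\{a,b\}$ meets $\beta$.}
\end{equation}

We order each arc from $a$ to $b$, and write $\alpha(u,u')$ for the open subarc between $u$ and $u'$. A neck $S$ has exactly one point on each of $\alpha,\beta,\gamma$. We call these its \emph{left}, \emph{middle}, and \emph{right} points and denote them by $u(S),v(S),w(S)$. Each arc lies in $A^-(S)$ before its point of $S$ and in $A^+(S)$ after it. We write $S'\leq S$ if the inequality holds on all three arcs, which is the same as $S'\subseteq L(S)$. We let $S\wedge S'$ consist of the lower of the two points on each arc.

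\begin{lemma}
\label{lem:necks}
Let $S,S'$ be necks.
\begin{enumerate}[(i)]
\item The points $u(S),v(S),w(S)$ do not depend on the frame. Neither does the order of the left points of necks, or that of the right points.
\item $S\wedge S'$ is a neck.
\item If $S'\leq S$, then $L(S')\subseteq L(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given two frames, follow the arcs of the first from $a$ to $S$ and those of the second from $S$ to $b$. This gives a third frame. Its left-to-right order agrees with that of the first frame at $a$ and with that of the second at $b$. So the two frames label $S$ in the same way. Also, $u(S')<u(S)$ if and only if $u(S')\in A^-(S)$. This proves (i).

Consider a path in $A$ from $a$ which avoids $S\wedge S'$. Suppose that it meets $S\cup S'$, and let $z$ be the first such point. We may assume that $z\in S\setminus S'$. Since $z\notin S\wedge S'$, it lies above the point of $S'$ on its arc, so $z\in A^+(S')$. But $z$ was reached from $a$ without meeting $S'$, which is impossible. So the path avoids $S\cup S'$ and stays in $A^-(S)\cap A^-(S')$. This proves (ii). Applying it when $S'\leq S$ gives (iii), since $A^-(S')$ is the component of $a$ in $A\setminus S'$.
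\end{proof}

For two left points $u,u'$ of necks, we write $u\sim u'$ if $u=u'$ or if $A\setminus\{u,u'\}$ is disconnected. We use the same definition for right points. The next two lemmas hold for right points too, with the roles of $\alpha$ and $\gamma$ exchanged.

\begin{lemma}
\label{lem:links}
The relation $\sim$ is an equivalence relation, and its classes are intervals in the ordered set of left points. Moreover, if $S,S'$ are necks with $u=u(S)<u'=u(S')$, then the following are equivalent.
\begin{enumerate}[(a)]
\item $u\not\sim u'$.
\item Some connected subset of $A\setminus\{u,u'\}$ meets both $\alpha(u,u')$ and $\beta\cup\gamma$.
\item There is a path from $\alpha(u,u')$ to $\beta$ which, apart from its terminal point, avoids $\beta\cup\gamma$ and lies in $A^+(S)\cap A^-(S')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let two distinct left points be visited at times $r<r'$. They do not separate $a$ from $b$. Hence they are equivalent if and only if $P=Y(r,r')$ is disjoint from $Y[s,r)\cup Y(r',t]$, in which case we call $(r,r')$ \emph{free}. For three such times $r<r'<r''$, if two of $(r,r')$, $(r',r'')$, $(r,r'')$ are free then so is the third. Thus $\sim$ is an equivalence relation.

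Suppose that $u\sim u'$ and let $P$ be as above. It is a component of $A\setminus\{u,u'\}$ which contains neither $a$ nor $b$, so it is disjoint from $\beta\cup\gamma$. The arc $\alpha$ meets both arms of $Y$ at $u$, so it meets $P$. Therefore $\alpha(u,u')\subseteq P$. This shows that (b) implies (a).

Suppose also that $S''$ is a neck whose left point $u''$ lies between $u$ and $u'$. Then $S''\cap P=\{u''\}$. The parts of $P$ traced before and after the visit to $u''$ lie on different sides of $S''$, so they are disjoint. Hence $u''\sim u$, and the classes are intervals.

If (a) holds, there is a path in $A\setminus\{u,u'\}$ from $\alpha(u,u')$ to $\beta\cup\gamma$. Stop it when it first hits $\beta\cup\gamma$. Before then it avoids $S\cup S'$, so it stays in $A^+(S)\cap A^-(S')$. Its terminal point is therefore not $a$ or $b$, and it lies on $\beta$ by \eqref{eqn:planar}. This gives (c). Clearly (c) implies (b).
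\end{proof}

We call a path as in (c) a \emph{link}. Its terminal point $z$ satisfies
\begin{equation}
\label{eqn:landing}
v(S)\leq z\leq v(S').
\end{equation}

\begin{lemma}
\label{lem:locally_finite}
Every compact subarc $K$ of $\alpha\setminus\{a,b\}$ meets only finitely many classes of left points.
\end{lemma}
\begin{proof}
Let $\delta=\dist(K,\beta\cup\gamma)>0$. Suppose that $S_1,\ldots,S_n$ are necks whose left points $u_1<\cdots<u_n$ lie in $K$ and are pairwise inequivalent. Let $\Gamma_k$ be a link for $S_k,S_{k+1}$ with its terminal point removed. Choose $z_k\in\Gamma_k$ at distance $\delta/2$ from $K$. Then $z_k$ is at distance at least $\delta/2$ from each of the necks.

Let $k<l$. We have $\Gamma_k\subseteq A^-(S_{k+1})$. The path $\Gamma_l$ starts in $A^+(S_{k+1})$ and avoids $\beta\cup\gamma$. It also avoids $u_{k+1}$, which lies in $L(S_l)$. Hence $\Gamma_l\subseteq A^+(S_{k+1})$. So every connected subset of $A$ containing $z_k$ and $z_l$ meets $S_{k+1}$, and has diameter at least $\delta/2$. Since $A$ is uniformly locally connected, $|z_k-z_l|$ is bounded below in terms of $\delta$ and $A$. This bounds $n$.
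\end{proof}

\subsection{Definition and properties of the staircase}
\label{subsec:staircase}

By Lemmas~\ref{lem:links} and~\ref{lem:locally_finite}, we can number the classes of left points by consecutive integers in increasing order. We do the same for right points. Let $i(S)$ and $j(S)$ be the numbers of the classes of $u(S)$ and $w(S)$, and let $p(S)=(i(S),j(S))$.

\begin{definition}
The \emph{staircase} of $A$ is the set $\Sigma=\{p(S):S\text{ is a neck}\}\subseteq\Z^2$, viewed modulo translation. The \emph{staircase rooted at a neck $S$} is
\[ \Sigma_S=\{q-p(S):q\in\Sigma,\ q\leq p(S)\},\]
where $\Z^2$ is ordered coordinatewise.
\end{definition}

The rooted staircase does not depend on the choice of numbering. At this stage we have not ruled out that $\Sigma$ is empty.

\begin{lemma}
\label{lem:chain}
\begin{enumerate}[(i)]
\item The set $\Sigma$ is totally ordered.
\item If $S$ and $S_1,S_2,\ldots$ are necks with $\tau(S_k)\to s$, then $i(S_k)<i(S)$ and $j(S_k)<j(S)$ for all large $k$.
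\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $i(S)<i(S')$ and $j(S)>j(S')$. Applying \eqref{eqn:landing} to a link from $\alpha$ and to a link from $\gamma$ gives $v(S)\leq v(S')\leq v(S)$. Call this common point $v$. The link from $\alpha$ approaches $v$ from within $A^+(S)\cap A^-(S')$. However, $v$ is visited once, so a punctured neighborhood of $v$ is covered by two arms. Since $\beta$ passes through $v$, one arm lies in $A^-(S)\cap A^-(S')$ and the other in $A^+(S)\cap A^+(S')$. This contradiction proves (i).

For small $\delta$, the set $Y(s,s+\delta]$ lies in $A^-(S)$. It covers a punctured neighborhood of $a$ in $A$, since $a$ is visited once. So for some $\delta'\in(0,\delta)$, the continuum $Y[s+\delta',s+\delta]$ meets all three arcs of the frame. It does not contain $a$, and $S_k\to a$. For large $k$, it therefore satisfies Lemma~\ref{lem:links}(b) for the pair $u(S_k),u(S)$ and for the pair $w(S_k),w(S)$. This proves (ii).
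\end{proof}

\begin{lemma}
\label{lem:invariance}
Fix a space $A_0$ with two marked points. The beads of regular paths which are homeomorphic to $A_0$ have at most six different staircases.
\end{lemma}
\begin{proof}
We may assume that $A_0$ has a frame. Fix one and number its arcs. A homeomorphism from $A_0$ to a bead takes this frame to a frame of the bead, so it induces a left-to-right order of the three numbered arcs. Suppose that two beads induce the same order. Then there is a homeomorphism between them which takes a frame to a frame and preserves the names $\alpha,\beta,\gamma$. It preserves necks and the relation $\sim$. By Lemma~\ref{lem:necks}(i), it also preserves left and right points and their orders. So the two staircases agree.
\end{proof}

Our last lemma says that $\Sigma_S$ depends only on the part of the bead below $S$.

\begin{lemma}
\label{lem:locality}
Let $Y,Y'$ be regular paths which agree on $[0,t]$. Suppose that $A=Y[s,t]$ is a bead of $Y$ and that $A'=Y'[s,t']$ is a bead of $Y'$, where $t'\geq t$.
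\begin{enumerate}[(i)]
\item Every neck $S$ of $A'$ with $\tau(S)<t$ is a neck of $A$.
\item Every neck $S$ of $A$ with $L(S)\cap Y'[t,t']=\emptyset$ is a neck of $A'$.
\end{enumerate}
In both cases, $\tau(S)$ and $\Sigma_S$ are the same for $A$ and for $A'$.
\end{lemma}
\begin{proof}
Statements (i) and (ii) follow from \eqref{eqn:sides}. So does the fact that $\tau(S)$ and $L:=L(S)$ are the same for both beads. In both cases $L$ is disjoint from $Y'[t,t']$. Hence, by Lemma~\ref{lem:necks}(iii), the necks contained in $L$ are the same for both beads.

Take a frame of $A$ up to $S$ and continue it by a frame of $A'$. This gives frames of the two beads which agree in $L$. Their arcs have the same names, because the order can be read at $a$. A link between two necks contained in $L$ lies in $L$. So by Lemma~\ref{lem:links}, the relation $\sim$ on the left and right points of these necks is the same for both beads.

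It remains to see that $\Sigma_S$ is determined by these necks. If $S''$ is any neck, then $S''\wedge S$ is a neck contained in $L$. Therefore every left point below $u(S)$, and every right point below $w(S)$, belongs to a neck contained in $L$. Also, if $p(S'')\leq p(S)$ then $p(S''\wedge S)=p(S'')$. This completes the proof.
\end{proof}

\section{The type of a bead has no atoms}
\label{sec:nonatomic}

\subsection{Overview}
\label{subsec:overview}

The aim of this section is the following theorem.

\begin{theorem}
\label{thm:beads}
Fix a space $A_0$ with two marked points. Almost surely, no bead of the Brownian excursion is homeomorphic to $A_0$.
\end{theorem}

Let $\CW$ be a Borel collection of subsets of $\Z^2$. We call $S$ a \emph{$\CW$-neck} if $\Sigma_S\in\CW$, and for each bead we set
\[ \tau_\CW=\inf\{\tau(S):S\text{ is a $\CW$-neck}\},\quad\text{where}\quad\inf\emptyset=\infty.\]
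In Section~\ref{subsec:recurrence} we show that $\tau_\CW$ is always $s$ or $\infty$. The reason is that a bead of unit size can be prolonged to have size $x$ with probability of order $x^{-1/2}$, without changing its beginning. This is the same order as the total mass of beads of size larger than $x$. So if a unit bead could have a first $\CW$-neck, then a positive fraction of all large beads would have their first $\CW$-neck at unit scale. That is incompatible with scaling.

In Section~\ref{subsec:runs} we show that every staircase has arbitrarily long horizontal or vertical runs. We combine the two facts in Section~\ref{subsec:completing}.

\subsection{Patterns recur at the start of a bead}
\label{subsec:recurrence}

\begin{lemma}
\label{lem:prolong}
Let $\pi\colon[0,T]\to\overline\h$ be a path with $\pi(0)=0$ and $\pi(0,T]\subseteq\h$. Let $F\subseteq\pi[0,T]$ be compact and connected with $0\in F$, and let $U$ be the unbounded component of $\h\setminus F$. Suppose that $0<T_0<T_1\leq T$, that $\pi[T_0,T]\subseteq U$, and that $\pi$ is not constant on $[T_0,T_1]$. Let $Y'$ be $\pi$ followed by a Brownian excursion from $\pi(T)$.

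There is $c>0$ such that for all large $x$, the following both hold with probability at least $cx^{-1/2}$.
\begin{enumerate}[(i)]
\item $Y'[T,\infty)\cap F=\emptyset$.
\item There is $r>T$ such that $\hcap(Y'[0,r])\geq x$ and $Y'$ has no cut time in $[T_1,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\noindent{\it Step 1. An excursion with a long stretch free of cut times.} Let $K\subseteq\h$ be a closed disk. For a path $Z$, let $G_x$ be the event that there are times $r_1<r_2$ such that $Z(r_1)\in K$, $Z$ has no cut time in $(r_1,r_2)$, and $\hcap(Z[0,r_2])\geq x$. Let $f_x(w)$ be the probability of $G_x$ for an excursion from $w$. We claim that for a suitable $K$ there is $c_1>0$ with
\begin{equation}
\label{eqn:fx}
\int_K f_x(w)\,dw\geq c_1x^{-1/2}\quad\text{for all large }x.
\end{equation}
Let $\Phi$ be the indicator of the event
\[ \{s>1,\ Y(1)\in K,\ Y(s)\in K,\ \hcap(Y[0,s])\leq C\}.\]
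There are beads which start after time $1$, so $\Lambda(\Phi)>0$ if $K$ and $C$ are large. When $x>C$, at most one bead has $\Phi=1$ and $|\xi|>x$. By \eqref{eqn:virag}, such a bead exists with probability $\Lambda(\Phi)c_0x^{-1/2}$.

On this event, $Y(1+\cdot)$ satisfies $G_x$ with $r_1=s-1$ and $r_2=t-1$. Indeed, each time in $(s,t)$ lies between two times in $(s,t)$ at which $Y$ takes the same value. Also, by subadditivity,
\[ \hcap(Y[1,t])\geq\hcap(Y[0,t])-\hcap(Y[0,1])\geq|\xi|.\]
Since $Y(1)$ has a bounded density, the Markov property gives \eqref{eqn:fx}.

\noindent{\it Step 2. Attaching it to $\pi$.} Condition on (i), which has positive probability. The image of $Y'|_{[T,\infty)}$ under $g_F$ is then a time change of an excursion $Z$. With positive probability, $Z[0,1/2]$ contains a closed curve $\Gamma$ which separates $K$ from $\infty$, and $Z(1/2,1]$ meets $g_F(\pi(T_0,T_1))$. On this event, the sub-probability density of $Z(2)$ is bounded below on $K$. By \eqref{eqn:fx} and the Markov property, with probability at least $c_2x^{-1/2}$ this event occurs and $Z(2+\cdot)$ satisfies $G_x$.

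We check that (ii) then holds, with $r$ corresponding to time $2+r_2$ for $Z$. The visit to $\pi(T_0,T_1)$ closes a loop of $Y'$ which begins before $T_1$ and ends after $\Gamma$ has been traced. Since $Z(2+r_1)\in K$ and $Z$ is transient, $Z$ hits $\Gamma$ after time $2+r_1$. This closes a second loop, which begins while $\Gamma$ is being traced and ends after time $2+r_1$. The times inside these two loops are not cut times, and neither are the times corresponding to $(2+r_1,2+r_2)$. Together these cover $[T_1,r)$. Finally, $\hcap(Y'[0,r])\geq\hcap(Z[2,2+r_2])\geq x$.
\end{proof}

\begin{proposition}
\label{prop:recurrence}
Fix $\CW$. Almost surely, every bead $Y[s,t]$ has $\tau_\CW\in\{s,\infty\}$.
\end{proposition}
\begin{proof}
\noindent{\it Step 1. Setup.} For a bead with $\tau_\CW<\infty$, put
\[ m=\hcap(Y[0,\tau_\CW])-\hcap(Y[0,s]),\]
and put $m=\infty$ otherwise. The map $g_{Y[0,s]}$ preserves necks, their labels, and $\sim$. So $m$ is a function of $\xi$, and it scales in the same way as $|\xi|$. We have $m>0$ if $\tau_\CW>s$.

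Suppose that the proposition is false. Then there are constants $T,C$ for which the following event $H$ has positive probability: $\hcap(Y[0,T])\leq C$, and $Y$ has a bead $Y[s,t]$ with $t<T$ and $s<\tau_\CW<\infty$.

Let $Y'$ agree with $Y$ up to time $T$ and continue as an excursion which is conditionally independent of $Y$. Then $Y'$ is also a Brownian excursion from $0$. Let $E_x$ be the event that $Y'$ has a bead $Y'[s,t']$ with
\[ \hcap(Y'[0,s])\leq C,\qquad 0<m\leq C,\qquad |\xi|>x/2.\]

\noindent{\it Step 2. Lower bound.} Condition on $Y$ and suppose that $H$ occurs. Let $S$ be a $\CW$-neck of the bead $Y[s,t]$ and let $F=Y[0,s]\cup L(S)$. Choose $T_0\in(\tau(S),t)$ and put $T_1=t$. The set $Y[T_0,\infty)$ is connected, unbounded, and disjoint from $F$. So Lemma~\ref{lem:prolong} applies to $\pi=Y|_{[0,T]}$.

On the event in that lemma, $s$ is a cut time of $Y'$ and there is no cut time of $Y'$ in $(s,r)$. Hence $Y'$ has a bead $A'$ which starts at time $s$ and has size at least $x-C$. By Lemma~\ref{lem:locality}(ii), $S$ is a $\CW$-neck of $A'$, so $m\leq C$ for $A'$. By Lemma~\ref{lem:locality}(i), every $\CW$-neck of $A'$ with $\tau<t$ is a $\CW$-neck of $Y[s,t]$, so $m>0$ for $A'$. Thus $E_x$ occurs if $x$ is large. Fatou's lemma now gives
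\[ \liminf_{x\to\infty}x^{1/2}\,\p[E_x]>0.\]

\noindent{\it Step 3. Upper bound.} By Theorem~\ref{thm:virag},
\[ \p[E_x]\leq\Lambda(\hcap\leq C)\,c_0(x/2)^{-1/2}\;\bn\big(0<m\leq 2C/x\;\big|\;|\xi|>1\big).\]
The last factor tends to $0$ as $x\to\infty$. This contradicts Step 2.
\end{proof}

\subsection{Long runs}
\label{subsec:runs}

For $M\in\N$, let $\CW_M$ be the collection of subsets of $\Z^2$ which contain $(0,-n)$ or $(-n,0)$ for some $n\geq M$.

\begin{proposition}
\label{prop:runs}
Almost surely, every bead $Y[s,t]$ has $\tau_{\CW_M}=s$ for every $M\in\N$.
\end{proposition}
\begin{proof}
\noindent{\it Step 1. Overview and setup.} Fix $M$ and suppose that the claim fails. By Proposition~\ref{prop:recurrence}, there is a constant $T$ such that with positive probability $Y$ has a bead $Y[s,t]$ with $t<T$ and no $\CW_M$-neck. Let $Y'$ agree with $Y$ up to time $T$ and continue conditionally independently, as before. Condition on $Y$ and suppose that this event occurs.

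We will show that, with positive conditional probability, $Y'$ has a bead $A'$ which starts at time $s$ and has a $\CW_M$-neck. By Lemma~\ref{lem:locality}(i), the bead $A'$ then has $t\leq\tau_{\CW_M}<\infty$. This contradicts Proposition~\ref{prop:recurrence}.

\noindent{\it Step 2. A curve to follow.} Let $U$ be the unbounded component of $\h\setminus Y[0,s]$. It contains $Y(s,T]$. Choose two distinct points $z_1,z_2\in Y(s,t)$. We take a real analytic curve $\omega\colon[0,1]\to U$ with $\omega(0)=Y(T)$ and $\omega'\neq0$, and parameters
\[ 0<\rho<r_M<\cdots<r_0<r_0'<\cdots<r_M'<1,\]
with the following properties. Here $P_k^-=[0,\rho]\cup[r_k,r_k']$ and $P_k^+=[\rho,r_k]\cup[r_k',1]$.
\begin{enumerate}[(a)]
\item For $0\leq k\leq M$, the set $\omega(P_k^+)$ is disjoint from $Y[0,T]$. If $r\in P_k^-$, $r'\in P_k^+$, and $\omega(r)=\omega(r')$, then $r=r'$.
\item For $1\leq k\leq M$, the arcs $\omega(r_k,r_{k-1})$ and $\omega(r_{k-1}',r_k')$ cross transversally. So do $\omega(\rho,r_M)$ and $\omega(r_M',1)$.
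\item The arc $\omega(r_0,r_0')$ contains a simple loop, closed by a transversal crossing, which separates $z_1$ from $z_2$.
\item There is a closed half-disk $Q$ centered at $0$ which contains a neighborhood in $\overline\h$ of $Y[0,T]\cup\omega(P_M^-)$ but does not contain $\omega(1)$.
\end{enumerate}

To construct $\omega$, choose $R$ with $Y[0,T]\subseteq\{\re\, z<R-1\}$, and consider the horizontal lanes at heights $3$, $2$, and $1$ in $\{\re\, z\geq R\}$. The curve goes from $Y(T)$ to the top lane and follows it to $\re\, z=R+M+2$. It turns around and comes back along the middle lane. It then makes the loop in (c) inside $U\cap\{\re\, z<R\}$, and goes far to the right along the bottom lane. While doing so, in each strip $\{R+k<\re\, z<R+k+1\}$ with $0\leq k\leq M$ it rises to height $5/2$ and comes down again, so that it crosses the middle lane.

We let $\rho$ be the time at which the top lane is at $\re\, z=R$. We let $r_k$ and $r_k'$ be the times at which the middle and bottom lanes are at $\re\, z=R+k$. This gives a smooth immersed curve satisfying (a)--(d). These properties are stable under small $C^1$ perturbations, so we can take $\omega$ to be a polynomial.

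\noindent{\it Step 3. The Brownian path.} Apply Lemma~\ref{lem:tube} to $\omega$ and the parameters above, with $\eta$ small. With positive probability, $Y'$ follows $\omega$ to within distance $\eta$ after time $T$, has local cut times $\theta,t_k,t_k'$ corresponding to $\rho,r_k,r_k'$, and afterwards avoids $Q$ forever. We work on this event.

For small $\eta$, the path $Y'|_{[T,\infty)}$ avoids $Y[0,s]$, so $s$ is a cut time of $Y'$. There is no cut time in $(s,t)$. By (c), at some time in $(t_0,t_0')$ the path returns to $Y(s,t)$. By the last crossing in (b), at some time after $t_M'$ it returns to $Y'(\theta,t_M)$. Since $t_M<t_0$, these two loops show that there is no cut time in $[t,t_M']$. So the bead $A'$ which starts at time $s$ ends after time $t_M'$.

By (a) and compactness, if $\eta$ is small then the parts of the path corresponding to $P_k^-$ and $P_k^+$ can only meet near the parameters $\rho,r_k,r_k'$. The local cut times prevent this. Together with (d) and \eqref{eqn:sides}, this shows that
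\[ S_k=\{Y'(\theta),Y'(t_k),Y'(t_k')\},\qquad 0\leq k\leq M,\]
are necks of $A'$, with $S_0\leq\cdots\leq S_M$.

\noindent{\it Step 4. Conclusion of the proof.} For $1\leq k\leq M$, the part of $A'$ between $S_{k-1}$ and $S_k$ is
\[ N_k=(A')^+(S_{k-1})\cap (A')^-(S_k)=Y'(t_k,t_{k-1})\cup Y'(t_{k-1}',t_k').\]
It is path connected by (b). Fix a frame of $A'$. The arc through $Y'(\theta)$ does not meet $N_k$, because $Y'(\theta)$ belongs to both necks. The other two arcs both run through $N_k$. By \eqref{eqn:planar}, the arc through $Y'(\theta)$ is not $\beta$.

Suppose that it is $\alpha$. Then all of the $S_k$ have the same left point. The set $N_k$ connects $\gamma(w(S_{k-1}),w(S_k))$ to $\beta$, so $j(S_k)>j(S_{k-1})$ by Lemma~\ref{lem:links}. Hence $p(S_0)-p(S_M)=(0,-n)$ for some $n\geq M$. If the arc is $\gamma$, we obtain $(-n,0)$ in the same way. In either case $S_M$ is a $\CW_M$-neck.
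\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:beads}}
\label{subsec:completing}

\begin{proof}[Proof of Theorem~\ref{thm:beads}]
By Lemma~\ref{lem:invariance}, it suffices to show for each fixed $\Sigma^0\subseteq\Z^2$ that a.s.\ no bead has staircase $\Sigma^0$. By Proposition~\ref{prop:runs}, we may assume that $\Sigma^0$ is non-empty. Fix $p^0\in\Sigma^0$ and let $\CW$ consist of the single set $\{q-p^0:q\in\Sigma^0,\ q\leq p^0\}$. We work on the a.s.\ event that Proposition~\ref{prop:recurrence} holds for this $\CW$ and that Proposition~\ref{prop:runs} holds.

Suppose that a bead has staircase $\Sigma^0$. Then it has a $\CW$-neck $S$, so $\tau_\CW=s$. By Lemma~\ref{lem:chain}(ii), it has another $\CW$-neck $S'$ with $p(S')=p(S)-(k,l)$ for some $k,l\geq1$. Since $\Sigma_{S'}=\Sigma_S$, the part of $\Sigma$ below $p(S)$ is mapped into itself by the translation by $-(k,l)$. In particular,
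\[ p_n:=p(S)-n(k,l)\in\Sigma\quad\text{for all }n\geq0.\]

Let $M=2\max(k,l)+1$. By Proposition~\ref{prop:runs} and Lemma~\ref{lem:chain}(ii), there is a $\CW_M$-neck whose position $q$ satisfies $q\leq p(S)$. Suppose that $q'=q-(0,n')\in\Sigma$ with $n'\geq M$; the other case is symmetric. For some $n$, the second coordinates of both $p_n$ and $p_{n+1}$ lie strictly between those of $q'$ and $q$. Since $\Sigma$ is totally ordered, $q'\leq p_{n+1}\leq p_n\leq q$. So $p_n$ and $p_{n+1}$ have the same first coordinate. This contradicts $k\geq1$.
\end{proof}

\section{The topology of the trace}
\label{sec:proofs}

To deduce the main theorems, we need to find beads in every open subset of the trace which the rest of the path does not touch. We will look for them next to the point of the trace which is closest to a given point of the plane. The path near such a point looks like two independent excursions.

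\subsection{Blocks near a local minimum}

\begin{lemma}
\label{lem:two_excursions}
Let $Y,Y'$ be independent Brownian excursions from $0$ and fix a compact, locally connected metric space $X$. Almost surely, for every $\delta>0$, every neighborhood of $0$ contains a block of $Y[0,\delta]\cup Y'[0,\delta]$ which is not homeomorphic to any block of $X$.
\end{lemma}
\begin{proof}
Let $H_r$ be the event that $Y$ has a bead which is contained in $\{|z|<r\}$ and is disjoint from $Y'$. A bead is a compact subset of $\h$, so $Y'$ avoids it with positive conditional probability. By scale invariance, $\p[H_r]$ is a positive constant which does not depend on $r$. Hence $\bigcap_r H_r$ has positive probability. Neither path returns to $0$, so this event is determined by the restrictions of the paths to any initial time interval. By Blumenthal's $0$--$1$ law, it has probability one.

A bead of $Y$ which is close to $0$ and disjoint from $Y'$ is a block of $Y[0,\delta]\cup Y'[0,\delta]$, by Proposition~\ref{prop:regular} and (T1). By Lemma~\ref{lem:countable} and Theorem~\ref{thm:beads}, a.s.\ no bead of $Y$ is homeomorphic to a block of $X$.
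\end{proof}

\begin{lemma}
\label{lem:minimum}
Fix a compact, locally connected metric space $X$. Let $W$ be a planar Brownian motion and fix $z_0\neq W(0)$. The following holds a.s.\ for every time $\sigma>0$ at which $|W-z_0|$ has a local minimum. For all small $\delta>0$, every neighborhood of $W(\sigma)$ contains a block of $W[\sigma-\delta,\sigma+\delta]$ which is not homeomorphic to any block of $X$.
\end{lemma}
\begin{proof}
A continuous version of $\log(W-z_0)$ is a time change of a planar Brownian motion $Z$. The local minima of $|W-z_0|$ correspond to those of $\re\, Z$, and the exponential map is a local homeomorphism. Each local minimum of $\re\, Z$ is its minimum over some rational interval. So it suffices to prove the claim for $Z$ at the time $\sigma$ at which $\re\, Z$ attains its minimum over a fixed interval.

Given $\sigma$, the two parts of $\re\, Z$ seen from the minimum are independent Brownian meanders \cite{denisov}. The law of a meander is absolutely continuous with respect to that of a three-dimensional Bessel process \cite{imhof}. The process $\im\, Z$ is independent of $\re\, Z$. Therefore, up to a small time, the law of
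\[ \big(i(Z(\sigma+\cdot)-Z(\sigma)),\ i(Z(\sigma-\cdot)-Z(\sigma))\big)\]
is absolutely continuous with respect to that of two independent excursions. Now apply Lemma~\ref{lem:two_excursions}.
\end{proof}

\subsection{Proofs of the main theorems}

We will use two observations, which hold a.s. We call an interval \emph{rational} if its endpoints are rational.
\begin{enumerate}[(O1)]
\item If $z\in B(I)$ is not the image of an endpoint of $I$, then there is a rational interval $I'\subseteq I$ such that $B(I')$ and $B(I)$ agree in a neighborhood of $z$.
\item Let $I$ be rational and let $U\subseteq B(I)$ be open and non-empty. Then there is $z_0\neq0$ with rational coordinates such that $|B-z_0|$ attains its minimum over $I$ at a unique time $\sigma$, this time is interior to $I$, and $B(\sigma)\in U$. For each small $\delta$, the sets $B(I)$ and $B[\sigma-\delta,\sigma+\delta]$ then agree in a neighborhood of $B(\sigma)$.
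\end{enumerate}
Observation (O1) follows from continuity. For (O2), choose $z\in U$ which is not the image of an endpoint of $I$, and take $z_0$ close to $z$. The minimizing time is unique because the local minima of $|B-z_0|$ a.s.\ have distinct values. In particular, $B(\sigma)$ is visited only once during $I$, which gives the last assertion.

We will also use that a homeomorphism between open subsets of two spaces takes a block contained in the first subset to a block of the second space.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
We work on the a.s.\ event that Lemma~\ref{lem:minimum} holds for $B$, $X$, and all $z_0\neq0$ with rational coordinates. Suppose that $\varphi$ is a homeomorphism from a non-empty open set $U\subseteq B(I)$ onto an open subset of $X$. By (O1), after shrinking $U$ we may assume that $I$ is rational. By (O2) and Lemma~\ref{lem:minimum}, $U$ contains a block of $B(I)$ which is not homeomorphic to any block of $X$. But its image under $\varphi$ is a block of $X$. This contradiction proves the first assertion.

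For the second, condition on $B'$ and apply the first assertion with $X=B'(J)$ for each rational interval $J$. These spaces are locally connected, being continuous images of intervals. The general case follows from (O1) applied to $B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
\noindent{\it Step 1. A conditional form of Lemma~\ref{lem:minimum}.} Fix rational intervals $J$ and $[q,q']$ with $q>0$, and let
\[ X=B\big(J\setminus(q,q')\big).\]
This is a union of at most two continuous images of closed intervals or points, so it is compact and locally connected. It is determined by the restriction of $B$ to the complement of $(q,q')$.

Given this restriction, $B|_{[q,q']}$ is a Brownian bridge. For each $q''\in(q,q')$, its law on $[q,q'']$ is absolutely continuous with respect to that of Brownian motion. Therefore the conclusion of Lemma~\ref{lem:minimum} a.s.\ holds for this $X$ at every local minimum of $|B-z_0|$ in $(q,q')$. We work on the event that it holds for all rational $J$ and $[q,q']$ and all $z_0\neq0$ with rational coordinates.

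\noindent{\it Step 2. Conclusion of the proof.} Suppose that $\varphi\colon U\to V$ is as in the theorem and is not the identity. The set of $z$ with $\varphi(z)\neq z$ is open and non-empty, hence infinite. So we can choose such a $z$ for which neither $z$ nor $\varphi(z)$ is the image of an endpoint of $I$ or $J$. By (O1), after shrinking $U$ and $V$ we may assume that $I$ and $J$ are rational and that $\overline U\cap\overline V=\emptyset$.

Choose $z_0$ and $\sigma$ as in (O2). Since $B(\sigma)\in U$, there are rationals $0<q<\sigma<q'$ with $B[q,q']\cap V=\emptyset$. Then $V$ is an open subset of $X=B(J\setminus(q,q'))$. By Step 1, $U$ contains a block of $B(I)$ which is not homeomorphic to any block of $X$. Its image under $\varphi$ is a block of $X$, which is a contradiction.
\end{proof}

\appendix

\section{Auxiliary results}
\label{app}

\subsection{Following a curve with prescribed cut times}

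\begin{lemma}
\label{lem:tube}
Let $\omega\colon[0,1]\to\C$ be real analytic with $\omega'\neq0$, and let $0<r_1<\cdots<r_n<1$. Let $W$ be a Brownian motion from $\omega(0)$. There is $d>0$ with the following property. For each $\eta>0$ there is a stopping time $\sigma$ such that, with positive probability, $\sigma<\infty$ and there is an increasing homeomorphism $\psi\colon[0,1]\to[0,\sigma]$ for which
\begin{enumerate}[(i)]
\item $|W(\psi(r))-\omega(r)|\leq\eta$ for all $r\in[0,1]$, and
\item $\psi(r_k)$ is a cut time of $W$ on $\psi([r_k-d,r_k+d])$ for each $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $d<\min(r_1,1-r_n)$ so that $\omega$ extends holomorphically to the $3d$-neighborhood of $[0,1]$ and is injective on each disk of radius $3d$ centered on $[0,1]$. Fix $\eta'>0$ small.

Let $Y$ be a Brownian excursion from $0$ and let $Z=\eps\log Y$, which takes values in $\R\times(0,\pi\eps)$. Consider $Z$ from the first time that $\re\, Z=0$ until the first time that $\re\, Z=1$. With probability tending to $1$ as $\eps\to0$, the following two statements hold for this piece.
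\begin{itemize}
\item $\re\, Z$ never drops more than $\eta'$ below its running maximum.
\item For each $k$ there is a cut time $t_k$ with $|\re\, Z(t_k)-r_k|\leq\eta'$.
\end{itemize}
The first follows from the transience and scale invariance of $Y$, applied at finitely many levels spaced $\eta'/3$ apart. The second follows from the first, scale invariance, and the existence of cut times of $Y$.

Fix $\eps<\eta'$ for which these statements hold with positive probability. Given its starting point, the law of this piece of $Z$ is absolutely continuous with respect to that of a time-changed Brownian motion. After a vertical translation, we see that a Brownian motion $Z'$ from $0$, stopped when $\re\, Z'=1$, satisfies both statements and has $|\im\, Z'|\leq\pi\eta'$ with positive probability.

On this event we can reparameterize $Z'$ by $[0,1]$ so that $r_k$ corresponds to $t_k$ and $|Z'(r)-r|\leq10\eta'$ for all $r$. By conformal invariance, $\omega(Z')$ is a time change of $W$. The path $Z'$ is recovered from $W$ by lifting, so its terminal time corresponds to a stopping time for $W$. For small $\eta'$, (i) follows from the continuity of $\omega$ and (ii) from its injectivity on the disks above.
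\end{proof}

\subsection{Measurability}

By \eqref{eqn:sides}, the necks of a bead form a relatively closed set of triples $s<t_1<t_2<t_3<t$ which depends measurably on the path. Being a free interval, in the sense of the proof of Lemma~\ref{lem:links}, is also a closed condition. Together with Lemma~\ref{lem:locally_finite}, this shows that $p(S)$ is locally constant on the set of necks. Hence $\Sigma$, the rooted staircases, and $\tau_\CW$ can be computed from a measurably chosen countable dense family of necks.

In Section~\ref{sec:proofs}, the local minima and the blocks that we use can be enumerated measurably by means of rational intervals. The statement that one of these blocks is homeomorphic to a block of $X$ defines an analytic set of pairs consisting of the path and the compact set $X$. Analytic sets are universally measurable. This justifies applying Lemma~\ref{lem:minimum} conditionally on a random $X$.

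\end{document}
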